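# A short proof of global rigidity for hyperbolic lattice actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Rodriguez Hertz and Wang proved that a liftable action of a higher-rank lattice on a nilmanifold with hyperbolic linear data is semiconjugate to its linear data. They also proved that the semiconjugacy is a $C^\infty$ conjugacy if the action is smooth and contains an Anosov element. We give a short proof of both statements. It does not use cocycle superrigidity, Ratner's theorem, generic tori, or the rigidity of higher-rank abelian actions. The same method shows that the lifting hypothesis always holds on a finite-index subgroup.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite center, all of whose noncompact almost-simple factors have real rank at least $2$. Let $\Gamma<G$ be a lattice. Compact factors, reducible lattices and nonuniform lattices are allowed. Let $M=N/\Lambda$ be a compact nilmanifold, with $N$ simply connected.

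A linear map is *hyperbolic* if it has no eigenvalue of modulus $1$. Every lift $\tilde f:N\to N$ of a homeomorphism of $M$ satisfies $\tilde f(x\lambda)=\tilde f(x)L(\lambda)$ for all $\lambda\in\Lambda$, for a unique automorphism $L$ of $N$ preserving $\Lambda$. We call $L$ the *linear part* of $\tilde f$, and call it hyperbolic if $D_eL$ is. If an action of $\Gamma$ on $M$ lifts to an action on $N$, the linear parts form a homomorphism $\rho:\Gamma\to\operatorname{Aut}(N)$, the *linear data*. It defines an action on $M$.

**Theorem A** ([BRW, Theorems 1.3 and 1.7]). *Let $\alpha$ be an action of $\Gamma$ on $M$ by homeomorphisms that lifts to an action on $N$, with linear data $\rho$.*

1. *If $\rho(\gamma_0)$ is hyperbolic for some $\gamma_0\in\Gamma$, there is a continuous surjection $h:M\to M$, homotopic to the identity, with $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$ for all $\gamma\in\Gamma$.*
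2. *If moreover $\alpha$ acts by Lipschitz maps, then $h$ is Hölder.*
3. *If $\alpha$ is $C^\infty$ and some $\alpha(\gamma_0)$ is Anosov, then (1) applies and $h$ is a $C^\infty$ diffeomorphism.*

In [BRW] the conclusion is stated on a finite-index subgroup. We obtain it on all of $\Gamma$.

### Previous work

Earlier global rigidity theorems, such as those of Katok–Lewis–Zimmer [KLZ] and Margulis–Qian [MQ], assumed an invariant measure. The simplest proof of Theorem A that I know of is still the original one, surveyed in [S]. Its smooth part uses:

- Zimmer's cocycle superrigidity, the Livšic theorem and Ratner's orbit closure theorem, to find a Zariski dense semigroup of Anosov elements;
- arithmeticity and theorems of Prasad–Rapinchuk and Prasad–Raghunathan, to find a suitable abelian subgroup;
- the global rigidity theorem for abelian Anosov actions [RW], which rests on [FKS] and exponential mixing.

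Lee [L] treats a wider class of lattices under an invariant-measure hypothesis. Lee and Maldonado [LM] recently classified volume-preserving Anosov actions of lattices in higher-rank simple groups on arbitrary closed manifolds. Both papers use cocycle superrigidity, and [LM] refers to [BRW, RW, FKS] for $C^\infty$ regularity.

### What is new

**Smoothness.** All three steps above are replaced by one observation. On a torus, write $h=\mathrm{id}+u$. For an Anosov element, the expanding component of $u$ is smooth along stable leaves, and the contracting component is smooth along unstable leaves. A nonzero covector $\xi$ cannot annihilate both the stable and the unstable bundle. So one of the two components has rapidly decaying local Fourier transform in the direction $\xi$. Apply this to every conjugate of the Anosov element. Whichever component is obtained for each conjugate, together they span all the coordinates of $u$. Hence $u$ is smooth. No transversality between the foliations of different elements is needed.

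**The semiconjugacy.** Here we keep the idea of [BRW]: induce to $G$, use Franks's series [Fr] for one element, and spread invariance through centralizers and nonresonant roots. We recast it as a fixed point theorem on Banach spaces. This removes the suspension spaces, the homotopy lifting, the integrability estimates and the case analysis of root systems.

**No lifting hypothesis.** The fixed point theorem holds for every separable Banach space. Applying it to $C(M)/\mathbb R$ in place of $C(M)$ gives the following result, which is new to my knowledge. A map of $M$ is *affine* if it is an automorphism followed by a left translation.

**Theorem B.** *Let $\alpha$ be any action of $\Gamma$ on $M$ by homeomorphisms. Suppose that a lift of some $\alpha(\gamma_0)$ has hyperbolic linear part. Then the conclusions of Theorem A hold with $\rho$ replaced by an affine action of $\Gamma$. Moreover, the restriction of $\alpha$ to some finite-index subgroup lifts to an action on $N$.*

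In particular, every $C^\infty$ action of $\Gamma$ on a nilmanifold with an Anosov element is smoothly conjugate to an affine action. In [BRW], lifting is verified only under further hypotheses, such as cohomology vanishing or an invariant measure.

**Other credit.** The use of Fourier analysis and elliptic regularity along Anosov foliations goes back to de la Llave–Marco–Moriyón [LMM] and Rauch–Taylor [RT]. Fisher, Kalinin and Spatzier [FKS] used wave front sets to prove smoothness of conjugacies. Lemma 5 below is an estimate of this known type; compare [W, Proposition 6]. The foliations of several noncommuting Anosov elements were used, with transversality arguments, by Cawley [C] and in [KLZ].

## 2. Results used

Besides textbook Lie theory and ergodic theory, we use four classical facts. The first two concern only the lattice. The last two concern a single Anosov diffeomorphism.

**(F1) Margulis superrigidity** ([Mar]; for this form see [FM, §3]). Let $\mathbf G$ be a connected, simply connected semisimple algebraic $\mathbb R$-group whose almost $\mathbb R$-simple factors all have real rank at least $2$. Let $\rho$ be a finite-dimensional real representation of a lattice in $\mathbf G(\mathbb R)$. On a finite-index subgroup, $\rho(\gamma)=\tau(\gamma)\kappa(\gamma)$. Here $\tau$ is a continuous representation of $\mathbf G(\mathbb R)$, and $\kappa$ is a representation whose image is relatively compact and commutes with the image of $\tau$.

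**(F2) Kazhdan; Lubotzky–Mozes–Raghunathan** ([Mar, Ch. III], [LMR]). The group $\Gamma$ is finitely generated, and its finite-index subgroups have finite abelianization. Word length satisfies $|\gamma|\le C\,d(e,\gamma)+C$, where $d$ is a left-invariant Riemannian distance on $G$. (The inequality is usually stated for irreducible lattices. It is unaffected by products, finite index and compact kernels.)

**(F3) Franks–Manning** ([Fr], [Man]). An Anosov diffeomorphism of $M$ has hyperbolic linear part and is topologically conjugate to a hyperbolic automorphism. In particular it is topologically mixing, so all its stable leaves are dense [BS, §5.10].

**(F4) Stable foliation boxes** ([LMM, §2]; for (a) and (b) see also [W, Theorems 2 and 7], applied to the suspension flow). Let $f$ be a $C^\infty$ Anosov diffeomorphism of $M$, and fix a coordinate chart around $x_0$. There are open Euclidean balls $Y,T$ about $0$, and a homeomorphism $(y,t)\mapsto\Psi_t(y)$ from $Y\times T$ onto a neighborhood of $x_0=\Psi_0(0)$, with the following properties.

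- (a) Each $\Psi_t$ is a $C^\infty$ parametrization of an open piece of a stable leaf. Its $y$-derivatives of each order are bounded and continuous in $(y,t)$.
- (b) Lebesgue measure has the form $p_t(y)\,dy\,d\nu(t)$, with $\nu$ finite. The $y$-derivatives of $p_t$ of each order $k\ge0$ are bounded uniformly in $t$.
- (c) For $\phi\in C^\infty(M)$, the $y$-derivatives of $\phi\circ f^n\circ\Psi_t$ of each order are bounded uniformly in $t$ and $n\ge0$.

Part (a) is the stable manifold theorem. Part (b) is absolute continuity, with the usual infinite product formula for the densities.

Part (c) follows from the chain rule. In adapted leaf charts along an orbit, $f$ is a sequence of $\theta$-contractions, $\theta<1$, bounded in every $C^k$. Their compositions $g_n$ satisfy $\|D^kg_{n+1}\|\le\theta\|D^kg_n\|+C_k(1+\|g_n\|_{C^{k-1}})^k$. They are therefore bounded in every $C^k$, by induction on $k$.

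**Notation.** For a hyperbolic $A\in\mathrm{GL}(V)$, write $V=V^-\oplus V^+$ for the contracting and expanding subspaces, and $P^\pm$ for the projections. The norms of $A^nP^-$ and $A^{-n}P^+$ decay exponentially as $n\to+\infty$.

## 3. A fixed point theorem

**Theorem 1.** *Let $\rho:\Gamma\to\mathrm{GL}(V)$ be a finite-dimensional real representation with $\rho(\gamma_0)$ hyperbolic for some $\gamma_0$. Let $\pi$ be an isometric representation of $\Gamma$ on a separable real Banach space $B$. Then every affine action of $\Gamma$ on $W=B\otimes V$ with linear part $\pi\otimes\rho$ has a fixed point.*

### Setup

We may pass to a finite-index subgroup, because the barycenter of a finite orbit is fixed. We may also replace $G$ by a finite cover and $\Gamma$ by its preimage. Both operations preserve the existence of a hyperbolic element.

Some connected finite cover of $G$ maps with compact kernel onto a group $\mathbf G(\mathbb R)$ as in (F1). Indeed, let $\mathbf G$ correspond to the noncompact simple ideals of $\mathfrak g$. Take the identity component of the fiber product of $G$ and $\mathbf G(\mathbb R)$ over $\operatorname{Ad}\mathbf G(\mathbb R)$. Then $\Gamma$ maps with finite kernel onto a lattice in $\mathbf G(\mathbb R)$. By Selberg's lemma we may assume that $\rho(\Gamma)$ is torsion-free, so $\rho$ factors through that lattice.

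By (F1), we may now assume $\rho=\tau\kappa$, where $\tau$ is a continuous representation of $G$, and $\kappa$ is bounded and commutes with $\tau(G)$. Call $a\in G$ *$\tau$-hyperbolic* if $\tau(a)$ is hyperbolic. The element $\gamma_0$ is $\tau$-hyperbolic, since the commuting bounded factor does not change the moduli of eigenvalues.

Give $V$ a $\kappa$-invariant norm, and give $W=\operatorname{Hom}(V^*,B)$ the operator norm. Endomorphisms of $V$ act on $W$ with no larger norm. The linear part of the action is $\tau(\gamma)\sigma(\gamma)$, where $\sigma=\pi\otimes\kappa$ is isometric and commutes with $\tau(G)$.

Let $\mathcal F$ be the set of Borel maps $F:G\to W$ with $F(\gamma g)=\gamma\cdot F(g)$ for all $\gamma\in\Gamma$. Here and below, maps and identities on $G$ are taken almost everywhere. The group $G$ acts on $\mathcal F$ by $(aF)(g)=F(ga)$.

**Lemma 2.** *Every $\tau$-hyperbolic $a\in G$ has exactly one fixed point in $\mathcal F$.*

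*Proof.* Put $m(g)=d(g,\Gamma)$. Choose a Borel map $r:G\to\Gamma$ with $r(\gamma g)=\gamma r(g)$ and $d(g,r(g))=m(g)$. Then $F_0(g)=r(g)\cdot0$ belongs to $\mathcal F$. The elements of $\mathcal F$ are exactly the maps
$$F(g)=F_0(g)+\tau(g)\delta(g),\qquad\text{where }\ \delta(\gamma g)=\sigma(\gamma)\delta(g).$$
For such a *$\sigma$-equivariant* $\delta$, the norm $\|\delta\|$ is a function on the finite measure space $\Gamma\backslash G$. With $A=\tau(a)$, the condition $aF=F$ reads
$$\delta(g)-A\,\delta(ga)=\psi(g),\qquad \psi(g):=\tau(g)^{-1}\big(F_0(ga)-F_0(g)\big).\tag{1}$$
The map $\psi$ is $\sigma$-equivariant.

We first show that $\|\psi(g)\|\le Ce^{Cm(g)}$. By equivariance we may assume $r(g)=e$. Then $d(e,g)=m(g)$, $\psi(g)=\tau(g)^{-1}(r(ga)\cdot 0)$, and
$$d(e,r(ga))\le 2d(e,ga)\le2m(g)+2d(e,a).$$
The norm of $\tau(g)^{-1}$ is at most exponential in $d(e,g)$, and $\|\gamma\cdot0\|$ is at most exponential in $|\gamma|$. The bound follows from (F2).

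The function $m(ga)-m(g)$ on $\Gamma\backslash G$ is bounded in absolute value by $d(e,a)$. By Birkhoff's theorem, $m(ga^n)/n$ converges almost everywhere as $n\to\pm\infty$. By Poincaré recurrence the limits are $0$. Thus $\|\psi(ga^n)\|$ grows subexponentially, and
$$\delta(g)=\sum_{n\ge0}A^nP^-\psi(ga^n)-\sum_{n\ge1}A^{-n}P^+\psi(ga^{-n})$$
converges almost everywhere. It is $\sigma$-equivariant and solves (1).

The difference $\delta'$ of two solutions satisfies $\delta'(g)=A^n\delta'(ga^n)$ for all $n\in\mathbb Z$. By recurrence, for almost every $g$ the norm $\|\delta'(ga^n)\|$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. The first gives $P^-\delta'(g)=0$, and the second gives $P^+\delta'(g)=0$. ∎

**Lemma 3.** *Let $S\le G$ be a subgroup containing a $\tau$-hyperbolic element. Suppose $S$ contains the centralizer in $G$ of each of its $\tau$-hyperbolic elements. Then $S=G$.*

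*Proof.* Let $a\in S$ be $\tau$-hyperbolic, and let $\exp H$ be the real-split factor in its Jordan decomposition. This factor commutes with $a$, so it lies in $S$. It is $\tau$-hyperbolic, since the eigenvalues of $\tau(\exp H)$ are the moduli of those of $\tau(a)$.

Choose a maximal real-split abelian subalgebra $\mathfrak a\ni H$, with restricted root decomposition $\mathfrak g=\mathfrak g_0\oplus\bigoplus_\beta\mathfrak g_\beta$. Then $0$ is not a weight of $\mathfrak a$ on $V$, and $S\supset\exp\mathfrak g_0\supset\exp\mathfrak a$.

Call a root $\beta$ *good* if no weight of $V$ is a multiple of $\beta$. In that case there is $H'\in\ker\beta$ on which no weight vanishes. The element $\exp H'\in S$ is $\tau$-hyperbolic and centralizes $\exp\mathfrak g_\beta$, so $\exp\mathfrak g_\beta\subset S$. Since $G$ is connected, it suffices to show that $\mathfrak g_0$ and the good root spaces generate $\mathfrak g$.

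For each root $\eta$, choose an $\mathfrak{sl}_2$-triple $(X_\eta,H_\eta,Y_\eta)\in\mathfrak g_\eta\times\mathfrak a\times\mathfrak g_{-\eta}$, where $H_\eta$ is the coroot. All weights and roots take integer values on $H_\eta$.

Suppose $\beta$ is not good, so some $c\beta$ is a weight. The sum of the weight spaces $V_{(c+k)\beta}$, $k\in\mathbb Z$, is a module for the triple of $\beta$ on which $H_\beta$ has no zero eigenvalue. Hence $2c$ is an odd integer. Since $c\beta(H_\eta)\in\mathbb Z$ for every root $\eta$, we conclude:
$$\text{a root that is not good takes even values on all coroots.}\tag{2}$$

The irreducible component of the root system containing $\beta$ has rank at least $2$. So there is a root $\eta$, not proportional to $\beta$, making an acute angle with it. The positive integers $\beta(H_\eta)$ and $\eta(H_\beta)$ have product less than $4$. By (2), $\beta(H_\eta)=2$ and $\eta(H_\beta)=1$.

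Since $\beta(H_\eta)>0$, $\mathfrak{sl}_2$-theory applied to $\bigoplus_k\mathfrak g_{\beta+k\eta}$ gives $\mathfrak g_\beta=[X_\eta,\mathfrak g_{\beta-\eta}]$. The roots $\eta$ and $\beta-\eta$ both take the value $1$ on $H_\beta$. By (2), both are good. ∎

*Proof of Theorem 1.* Let $F\in\mathcal F$ be the fixed point of a $\tau$-hyperbolic element, and let $S$ be its stabilizer in $G$. If $a\in S$ is $\tau$-hyperbolic, then $F$ is its only fixed point, so the centralizer of $a$ fixes $F$. By Lemma 3, $S=G$. By Fubini's theorem, $F$ is almost everywhere constant. Its value is fixed by $\Gamma$. ∎

## 4. Regularity

### One map

Let $f$ be a homeomorphism of $M$, let $A\in\mathrm{GL}(V)$ be hyperbolic, and let $u:M\to V$ be continuous. Put $\phi=u\circ f-Au$. Iterating this identity and using that $u$ is bounded gives
$$P^+u=-\sum_{n\ge0}A^{-n-1}P^+\phi\circ f^n,\qquad P^-u=\sum_{n\ge1}A^{n-1}P^-\phi\circ f^{-n}.\tag{3}$$

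**Lemma 4.** *If $f^{\pm1}$ are Lipschitz and $\phi$ is Hölder, then $u$ is Hölder.*

*Proof.* Let $K$ be a Lipschitz constant for $f^{\pm1}$. For small $\theta>0$, the $\theta$-Hölder seminorm of $\phi\circ f^n$ is $O(K^{\theta|n|})$. So both series in (3) converge in $C^\theta$ if $\theta$ is small enough. ∎

Fix $x_0\in M$, a coordinate chart around it, and a nonzero covector $\xi_0$ at $x_0$. Call a continuous function $w$ *regular at* $(x_0,\xi_0)$ if there are a neighborhood $U$ of $x_0$ and an open cone $\mathcal C\ni\xi_0$ such that
$$\widehat{\chi w}(\xi)=O(|\xi|^{-k})\quad\text{on }\mathcal C,\qquad\text{for all }\chi\in C_c^\infty(U)\text{ and all }k.$$
The functions regular at $(x_0,\xi_0)$ form a vector space. If $w$ is regular at $(x_0,\xi_0)$ for every $\xi_0\neq0$, then $w$ is $C^\infty$ near $x_0$, because finitely many of the cones cover the unit sphere.

**Lemma 5.** *Suppose $f$ is a $C^\infty$ Anosov diffeomorphism and $\phi$ is $C^\infty$. Then at each $(x_0,\xi_0)$, at least one of $P^+u$ and $P^-u$ is regular.*

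*Proof.* The covector $\xi_0$ does not vanish on both $E^s(x_0)$ and $E^u(x_0)$. Replacing $(f,A)$ by $(f^{-1},A^{-1})$ preserves the hypotheses, and it exchanges the two bundles and the two projections. So we may assume that $\xi_0$ is nonzero on $E^s(x_0)$. We show that $w=P^+u$ is regular.

Take a box as in (F4). By (3) and (F4c), the $y$-derivatives of $w\circ\Psi_t$ of each order exist and are bounded uniformly in $t$. For some coordinate, say $y_1$, we have $\xi_0\cdot\partial_1\Psi_0(0)\ne0$. Shrink $Y$ and $T$, and choose an open cone $\mathcal C\ni\xi_0$ and $c>0$, so that
$$|\xi\cdot\partial_1\Psi_t(y)|\ge c|\xi|\qquad(\xi\in\mathcal C,\ y\in Y,\ t\in T).$$
Let $U$ be the image of $Y\times T$, and let $\chi\in C_c^\infty(U)$. By (F4b),
$$\widehat{\chi w}(\xi)=\int_T\int_Y e^{-i\xi\cdot\Psi_t(y)}\,(\chi w)(\Psi_t(y))\,p_t(y)\,dy\,d\nu(t).$$
The factor multiplying the exponential has compact support in $Y$, and its $y$-derivatives are bounded uniformly in $t$. The operator $i(\xi\cdot\partial_1\Psi_t)^{-1}\partial_1$ fixes the exponential. Its coefficient, and each $y$-derivative of that coefficient, is $O(|\xi|^{-1})$ on $\mathcal C$. Integrating by parts $k$ times gives the bound $O(|\xi|^{-k})$. ∎

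### The whole group

**Proposition 6.** *Let $\Gamma$ act on $M$ by $C^\infty$ diffeomorphisms, and let $\rho:\Gamma\to\mathrm{GL}(V)$ be a finite-dimensional real representation. Suppose some $\gamma_0$ is Anosov on $M$ and hyperbolic on $V$. Let $u:M\to V$ be continuous, and suppose $u\circ\gamma-\rho(\gamma)u$ is $C^\infty$ for every $\gamma\in\Gamma$. Then $u$ is $C^\infty$.*

*Proof.* Fix $(x_0,\xi_0)$ and consider the linear subspace
$$R=\{\ell\in V^*:\ \ell\circ u\text{ is regular at }(x_0,\xi_0)\}.$$
It suffices to prove $R=V^*$. Let $v\in V$ be annihilated by $R$. We show $v=0$.

Let $V^\pm$ be the subspaces associated with $\rho(\gamma_0)$. For each $\gamma\in\Gamma$, the element $\gamma^{-1}\gamma_0\gamma$ is Anosov on $M$ and hyperbolic on $V$, with subspaces $\rho(\gamma)^{-1}V^\pm$. By Lemma 5, $R$ contains the annihilator of one of these two subspaces. Therefore
$$\rho(\gamma)v\in V^-\cup V^+\qquad\text{for all }\gamma\in\Gamma.$$

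Let $\mathbf H$ be the identity component of the Zariski closure of $\rho(\Gamma)$. Its preimage $\Gamma'$ has finite index in $\Gamma$. The irreducible variety $\mathbf H$ is covered by the two closed sets defined by $gv\in V^-$ and $gv\in V^+$, so it equals one of them. Hence the $\Gamma'$-invariant space $V'=\operatorname{span}\rho(\Gamma')v$ lies in $V^-$ or in $V^+$.

If $V'\ne0$, the homomorphism $\Gamma'\to\mathbb R$, $\gamma\mapsto\log|\det(\rho(\gamma)|_{V'})|$, is nonzero on a power of $\gamma_0$. This is impossible, because $\Gamma'$ has finite abelianization. So $v=0$. ∎

### Smooth semiconjugacies are diffeomorphisms

**Lemma 7.** *Let $f$ be a $C^\infty$ Anosov diffeomorphism of $M$, and let $L$ be an affine map of $M$. Let $h$ be a $C^\infty$ map, homotopic to the identity, with $h\circ f=L\circ h$. Then $h$ is a diffeomorphism.*

*Proof.* Compute Jacobians with respect to Haar volume, which $L$ preserves. Put $J=|\det Dh|$ and $j_n=|\det Df^n|$. Then
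$$J(x)=J(f^nx)\,j_n(x).\tag{4}$$
Since $h$ has degree one, $J\ge\varepsilon>0$ on some nonempty open set $U$. By (4), $j_n\ge\varepsilon/\max J$ on $U$ for all $n\ge0$.

Every stable leaf meets $U$, by (F3). By compactness, every $x\in M$ is joined to some $y\in U$ by a path of uniformly bounded length in its stable leaf. Thus $d(f^kx,f^ky)$ decays exponentially, uniformly in $x$. Since $\log j_1$ is Lipschitz, $|\log j_n(x)-\log j_n(y)|$ is uniformly bounded. So there is $c>0$ with $j_n\ge c$ on $M$ for all $n\ge0$.

Now (4) gives $J\ge c\varepsilon$ on $\bigcup_{n\ge0}f^{-n}U$. This set is dense, so $J\ge c\varepsilon$ everywhere. Hence $h$ is a local diffeomorphism, and so a covering map. It is homotopic to the identity, so it has one sheet. ∎

## 5. Proof of Theorem A

In case (3), $\rho(\gamma_0)$ is hyperbolic by (F3). Write $\gamma x$ for both the action on $M$ and its lift to $N$.

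Let $N=N_1\supset N_2\supset\dots\supset N_{s+1}=\{e\}$ be the lower central series. Each $V_j=N_j/N_{j+1}$ is a vector space. It carries a representation $\rho_j$ induced by $\rho$, and $\rho_j(\gamma_0)$ is hyperbolic. Exponential coordinates give a smooth section $\iota_j:V_j\to N_j$ of the projection.

Consider continuous maps $\tilde h:N\to N$ with $\tilde h(x\lambda)=\tilde h(x)\lambda$ for $\lambda\in\Lambda$. The *defect* of such a map is
$$c(\gamma,x)=\tilde h(\gamma x)\,\big(\rho(\gamma)\tilde h(x)\big)^{-1}.$$
It is $\Lambda$-periodic in $x$, so it is a function on $\Gamma\times M$. It satisfies
$$c(\gamma\gamma',x)=c(\gamma,\gamma'x)\,\rho(\gamma)\big(c(\gamma',x)\big).\tag{5}$$
If we multiply $\tilde h$ on the left by a continuous map $w:M\to N$, the defect becomes
$$w(\gamma x)\,c(\gamma,x)\,\big(\rho(\gamma)w(x)\big)^{-1}.\tag{6}$$

We construct maps $\tilde h_j$ whose defect takes values in $N_j$, starting from $\tilde h_1=\mathrm{id}$. Given $\tilde h_j$, let $b$ be the projection of its defect to $V_j$. By (5),
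$$b(\gamma\gamma',x)=b(\gamma,\gamma'x)+\rho_j(\gamma)b(\gamma',x).\tag{7}$$
Therefore
$$(\gamma\cdot u)(\gamma x)=\rho_j(\gamma)u(x)-b(\gamma,x)\tag{8}$$
defines an affine action on $C(M,V_j)=C(M)\otimes V_j$. Its linear part is $\pi\otimes\rho_j$, where $\pi$ is the isometric action on $C(M)$ by composition. Theorem 1 gives a continuous $u$ with
$$u(\gamma x)-\rho_j(\gamma)u(x)=-b(\gamma,x)\qquad\text{for all }\gamma,x.\tag{9}$$
Put $\tilde h_{j+1}=(\iota_j\circ u)\,\tilde h_j$. By (6) and (9), its defect takes values in $N_{j+1}$.

The map $\tilde h_{s+1}$ has trivial defect, so it descends to a map $h:M\to M$ with $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$. It has the form $x\mapsto w(x)x$ with $w:M\to N$. The maps $x\mapsto\exp(t\log w(x))\,x$ give a homotopy from the identity to $h$. So $h$ has degree one and is surjective. This proves (1).

Suppose the action is Lipschitz and $\tilde h_j$ is locally Hölder. Then $b(\gamma_0,\cdot)$ is Hölder. By (9) and Lemma 4, $u$ is Hölder, so $\tilde h_{j+1}$ is locally Hölder. Induction proves (2).

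Suppose the action is $C^\infty$, $\alpha(\gamma_0)$ is Anosov, and $\tilde h_j$ is $C^\infty$. Then every $b(\gamma,\cdot)$ is $C^\infty$. By (9) and Proposition 6, so are $u$ and $\tilde h_{j+1}$. By induction $h$ is $C^\infty$, and by Lemma 7 it is a diffeomorphism. This proves (3). ∎

## 6. Proof of Theorem B

Let $\tilde\Gamma$ be the group of pairs consisting of an element $\gamma\in\Gamma$ and a lift of $\alpha(\gamma)$ to $N$. It is an extension of $\Gamma$ by the deck group. It acts on $N$, with linear parts $\rho:\tilde\Gamma\to\operatorname{Aut}(N)$. Defects are defined on $\tilde\Gamma\times M$ as before, and they satisfy (5) and (6).

The deck transformation $x\mapsto x\lambda$ has linear part $n\mapsto\lambda^{-1}n\lambda$, which acts trivially on each $V_j$. So $\rho_j$ is a representation of $\Gamma$, and $\rho_j(\gamma_0)$ is hyperbolic. For every $\tilde h$, the defect at this deck transformation is the constant $\lambda$.

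**The affine model.** We repeat §5 with a weaker inductive hypothesis: *modulo $N_j$, the defect $c(\gamma,x)$ of $\tilde h_j$ does not depend on $x$.*

Fix $x_0\in M$. In $N/N_{j+1}$, write $c(\gamma,x)=c(\gamma,x_0)\,b(\gamma,x)$ with $b(\gamma,x)\in V_j$. Since $V_j$ is central in $N/N_{j+1}$, identity (5) gives (7) up to a term independent of $x$. Thus (8) defines an affine action of $\tilde\Gamma$ on
$$C(M,V_j)/\{\text{constants}\}=\big(C(M)/\mathbb R\big)\otimes V_j .$$
Deck transformations act trivially, so this is an action of $\Gamma$.

Theorem 1, with $B=C(M)/\mathbb R$, gives a continuous $u$ satisfying (9) up to a term independent of $x$. By (6), $\tilde h_{j+1}=(\iota_j\circ u)\tilde h_j$ satisfies the inductive hypothesis for $j+1$. The added constants do not affect the use of Lemma 4 or Proposition 6.

At the end the defect is a function $c(\gamma)$ of $\gamma$ alone. By (5), the formula $\tilde\alpha_0(\gamma)n=c(\gamma)\,\rho(\gamma)(n)$ defines an action of $\tilde\Gamma$ on $N$. Each deck transformation acts as itself. So $\tilde\alpha_0$ descends to an affine action $\alpha_0$ of $\Gamma$ on $M$, and $h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h$. The other properties of $h$ follow as in §5.

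**A finite orbit.** We show by induction that a finite-index subgroup of $\Gamma$, acting through $\alpha_0$, fixes a point of $M_j=N/N_j\Lambda$. The space $M_1$ is a point.

Suppose a finite-index subgroup $\Gamma'$ fixes a point of $M_j$. The fiber of $M_{j+1}$ over this point is a torus $\mathbb T$, the quotient of $V_j$ by a lattice. The group $\Gamma'$ acts on it by $z\mapsto\rho_j(\gamma)z+t(\gamma)$, where $t$ is a $\mathbb T$-valued cocycle.

Evaluation on $q$ generators of $\Gamma'$ identifies the group of such cocycles with a closed subgroup of $\mathbb T^q$. It is therefore a compact abelian Lie group, and some multiple $kt$, $k\ge1$, lies on a one-parameter subgroup. Differentiating that subgroup shows that $kt$ is the projection of a $V_j$-valued cocycle.

By Theorem 1 for the lattice $\Gamma'$ and $B=\mathbb R$, this cocycle has the form $k(v-\rho_j(\gamma)v)$ for some $v\in V_j$. Hence $\rho_j(\gamma)v+t(\gamma)-v$ is a $k$-torsion point of $\mathbb T$ for every $\gamma\in\Gamma'$. So the image of $v$ in $\mathbb T$ has a finite orbit, which completes the induction.

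**Lifting.** We now have a finite-index subgroup $\Gamma'$ such that $\alpha_0(\Gamma')$ fixes a point $n_0\Lambda\in M$. Each element of $\Gamma'$ has exactly one preimage in $\tilde\Gamma$ that fixes $n_0$ under $\tilde\alpha_0$. These preimages form a subgroup mapping isomorphically onto $\Gamma'$. Its original action on $N$ is a lift of $\alpha|_{\Gamma'}$. ∎

## References

- [BRW] A. Brown, F. Rodriguez Hertz, Z. Wang, *Global smooth and topological rigidity of hyperbolic lattice actions*, Ann. of Math. 186 (2017), 913–972. Theorem numbers refer to arXiv:1512.06720.
- [BS] M. Brin, G. Stuck, *Introduction to Dynamical Systems*, Cambridge University Press, 2002.
- [C] E. Cawley, *The Teichmüller space of the standard action of $SL(2,\mathbb Z)$ on $\mathbb T^2$ is trivial*, Internat. Math. Res. Notices (1992); arXiv:math/9203203.
- [FKS] D. Fisher, B. Kalinin, R. Spatzier, *Global rigidity of higher rank Anosov actions on tori and nilmanifolds*, J. Amer. Math. Soc. 26 (2013), 167–198.
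- [FM] D. Fisher, G. Margulis, *Local rigidity for cocycles*, Surveys in Differential Geometry VIII (2003), 191–234.
- [Fr] J. Franks, *Anosov diffeomorphisms*, Proc. Sympos. Pure Math. 14 (1970), 61–93.
- [KLZ] A. Katok, J. Lewis, R. Zimmer, *Cocycle superrigidity and rigidity for lattice actions on tori*, Topology 35 (1996), 27–38.
- [L] H. Lee, *Rigidity theorems for higher rank lattice actions*, arXiv:2002.02485.
- [LM] H. Lee, A. Maldonado, *On the classification of volume-preserving Anosov actions by higher-rank lattices*, arXiv:2611.36597.
- [LMM] R. de la Llave, J. M. Marco, R. Moriyón, *Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation*, Ann. of Math. 123 (1986), 537–611.
- [LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000), 5–53.
- [Man] A. Manning, *There are no new Anosov diffeomorphisms on tori*, Amer. J. Math. 96 (1974), 422–429.
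- [Mar] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
- [MQ] G. Margulis, N. Qian, *Rigidity of weakly hyperbolic actions of higher real rank semisimple Lie groups and their lattices*, Ergodic Theory Dynam. Systems 21 (2001), 121–164.
- [RT] J. Rauch, M. Taylor, *Regularity of functions smooth along foliations, and elliptic regularity*, J. Funct. Anal. 225 (2005), 74–93.
- [RW] F. Rodriguez Hertz, Z. Wang, *Global rigidity of higher rank abelian Anosov algebraic actions*, Invent. Math. 198 (2014), 165–209.
- [S] R. Spatzier, *On the work of Zhiren Wang on rigidity in dynamics*, arXiv:2512.24444.
- [W] T. Weich, *On the support of Pollicott–Ruelle resonant states for Anosov flows*, Ann. Henri Poincaré 18 (2017), 37–52. Theorem numbers refer to arXiv:1511.08338.
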